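\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,esint,a4wide}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tail}{\mathrm{Tail}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\bx}{\bar x}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{\sc A sharp continuity criterion for mixed local and nonlocal anisotropic elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when De Giorgi's theorem holds for the sum of an anisotropic $(p_1,\dots,p_n)$-Laplace operator and a fractional $q$-Laplace operator of order $s$, both with bounded measurable coefficients. Let $p$ be the smallest of the exponents $p_i$ that exceed $sq$. Bounded weak solutions are continuous for all such coefficients if and only if $\frac1p+\sum_{p_i>p}\frac1{p_i}\le1$. If moreover $sq$ differs from every $p_i$, they are H\"older continuous. Without the nonlocal term the same criterion holds with $p=\min_ip_i$. This answers the continuity question for the anisotropic $p$-Laplace equation with measurable coefficients for all exponents and in every dimension. In particular, bounded minimizers can be discontinuous in the plane, with $p_1$ and $p_2$ arbitrarily close.
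\medskip

\noindent Keywords: Mixed local and nonlocal equation, anisotropic $p$-Laplace equation, measurable coefficients, H\"older continuity, expansion of positivity, discontinuous solutions.
\medskip

\noindent\textit{2020 Mathematics Subject Classification:} 35B65, 35B45, 35J70, 35J92, 35R11, 49N60.
\end{abstract}

\section{Introduction}
This article is concerned with the continuity of bounded weak solutions of
\begin{equation}\label{main}
-\dv\mathcal A(x,\nabla u)+\mathcal L(u)=0\quad\text{in }\Omega,
\end{equation}
where $\Omega\subset\R^n$ is open. The local operator has a separate growth exponent in each direction. We fix $1<p_1\le\dots\le p_n<\infty$, write $e(\zeta)=\sum_i|\zeta_i|^{p_i}$, and assume that $\mathcal A$ is a Carath\'eodory function with
\begin{equation}\label{structure}
\mathcal A(x,\zeta)\cdot\zeta\ge\Lambda^{-1}e(\zeta),\qquad|\mathcal A_i(x,\zeta)|\le\Lambda e(\zeta)^{1-1/p_i},
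\end{equation}
for some $\Lambda\ge1$. The nonlocal operator is
\[
\mathcal L(u)(x)=2\,\text{P.V.}\int_{\R^n}|u(x)-u(\bx)|^{q-2}(u(x)-u(\bx))K(x,\bx)\,d\bx,
\]
where $1<q<\infty$, $0<s<1$, and $K$ is a symmetric measurable kernel such that
\begin{equation}\label{kernel}
0\le K(x,\bx)\le\frac{\Lambda}{|x-\bx|^{n+sq}},\qquad\text{and}\qquad K(x,\bx)\ge\frac{\Lambda^{-1}}{|x-\bx|^{n+sq}}\ \text{ if }sq\ge p_1.
\end{equation}
The model problem is
\begin{equation}\label{model}
-\sum_{i=1}^n\partial_i\big(a_i(x)|\partial_iu|^{p_i-2}\partial_iu\big)+\mathcal L(u)=0,
\end{equation}
with measurable coefficients $a_i$ lying between two positive constants. Taking $K=0$ and $sq<p_1$, we include the purely local equation
\begin{equation}\label{local}
\sum_{i=1}^n\partial_i\big(a_i(x)|\partial_iu|^{p_i-2}\partial_iu\big)=0.
\end{equation}

We first recall what is known. Garain-Kinnunen \cite{GK}, building on Di Castro-Kuusi-Palatucci \cite{DKP}, developed the De Giorgi-Nash-Moser theory for $-\Delta_q u+\mathcal L(u)=0$, including H\"older continuity and Harnack inequalities. There all terms have the same homogeneity. This remains so for the anisotropic norms considered by Garain-Kim-Kinnunen \cite{GKK}. For local and nonlocal terms with different growth we refer to De Filippis-Mingione \cite{DM}, Ding-Fang-Zhang \cite{DFZ} and Biswas-Topp \cite{BT}, and for systems to Antonini-Baroni \cite{AB}. These works do not allow the growth of the local term to depend on the direction.

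When it does, continuity is a long-standing problem already for \eqref{local}. Giaquinta \cite{Gi} and Marcellini \cite{Ma} found unbounded solutions with $p_1=\dots=p_{n-1}=2<p_n$. Conditions for local boundedness were obtained by Boccardo-Marcellini-Sbordone \cite{BMS} and Fusco-Sbordone \cite{FS}. For constant coefficients and $p_1\ge2$, bounded solutions are Lipschitz continuous by Bousquet-Brasco \cite{BB}. For measurable coefficients, H\"older continuity is classical if all exponents coincide, and it follows from Morrey's embedding if $\sum_i1/p_i<1$. DiBenedetto-Gianazza-Vespri \cite{DGV} proved it when $p_n-p_1$ is small in terms of the data, which include the ellipticity constants. Particular equations with two distinct exponents have been studied by parabolic methods in \cite{LS,DMV,LSV,CSV}. In \cite{LSV,CSV}, for instance, one group of variables carries a Laplacian with constant coefficients.

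We show that the answer for \eqref{main} depends on the single number
\begin{equation}\label{Theta}
\Theta=\frac1p+\sum_{i:\,p_i>p}\frac1{p_i},\qquad\text{where}\quad p=\min\{p_i:p_i>sq\}.
\end{equation}
The exponent $p$ is counted once, whatever its multiplicity, and $\Theta=0$ if no $p_i$ exceeds $sq$. Our results are the following.
\begin{itemize}
\item If $\Theta\le1$, every bounded weak solution of \eqref{main} is continuous. It is locally H\"older continuous if $sq\notin\{p_1,\dots,p_n\}$ (Theorem \ref{cont}).
\item If $\Theta>1$, there are coefficients $a_i$ such that \eqref{model} has a bounded discontinuous weak solution for every kernel satisfying \eqref{kernel} (Theorem \ref{discont}).
\item For the local equation \eqref{local}, continuity of bounded solutions, their H\"older continuity and the Liouville property each hold for all coefficients if and only if
\begin{equation}\label{loccrit}
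\frac1{p_1}+\sum_{i:\,p_i>p_1}\frac1{p_i}\le1
\end{equation}
(Corollary \ref{loccor} and Theorem \ref{example}).
\end{itemize}

Thus bounded solutions of \eqref{local} are always H\"older continuous for the Giaquinta--Marcellini exponents $(2,\dots,2,p_n)$ with $p_n>2$. They can be discontinuous for $(p_1,2,\dots,2)$ with any $p_1<2$, and for $(2,3,3)$. The nonlocal term removes from the criterion exactly the exponents $p_i\le sq$. For example, it restores continuity for $(2,3,3)$ if and only if $sq\ge2$. To our knowledge, both directions are new also for $K=0$, apart from the special cases above. The ellipticity constant of our examples depends on the exponents, as it must by \cite{DGV}. When $sq$ equals one of the $p_i$ we prove continuity but make no claim about H\"older continuity.

The regularity proof uses De Giorgi's iteration in intrinsic boxes, as in DiBenedetto \cite{DiB}. The difficulty is that the shape of the box changes with the level, so measure estimates at different levels cannot be added. We add them on a lower dimensional slice that is common to all the boxes. The condition $\Theta\le1$ says that a function of finite energy cannot have a jump on this slice (Lemma \ref{iso}). In the directions with $p_i\le sq$, positivity is spread by the nonlocal interaction term used by Caffarelli-Chan-Vasseur \cite{CCV} and Cozzi \cite{Co}.

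The counterexample starts from an explicit discontinuous function and an explicit divergence free flux (Lemma \ref{explicit}). We make the relation between them diagonal by laminates. This step is an elementary case of convex integration, see M\"uller-\v Sver\'ak \cite{MS} and Astala-Faraco-Sz\'ekelyhidi \cite{AFS}.

Section 2 fixes the notation. Sections 3 and 4 contain the energy and trace estimates. They lead to the expansion of positivity in Section 5 and to continuity in Section 6. Discontinuous solutions of the local and of the mixed equation are constructed in Sections 7 and 8.

\section{Preliminaries}
We write $\gamma=sq$, $P=\max\{p_n,q\}$, $p_i'=p_i/(p_i-1)$ and $J_a(t)=|t|^{a-2}t$. The \emph{data} are $n,p_1,\dots,p_n,s,q,\Lambda$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on the data. Suprema, infima and oscillations are essential ones, and $u_\pm=\max\{\pm u,0\}$. A \emph{box} with radii $r_i$ is a set $Q=\prod_i(-r_i,r_i)$, and $\lambda Q$ has radii $\lambda r_i$.

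We split the variables as
\[
x=(\xi,y,z)\in\R^l\times\R^m\times\R^d,
\]
where $\xi$ collects the directions with $p_i\le\gamma$, $y$ those with $p_i=p$, and $z$ those with $p_i>p$. We put $\theta=\sum_{p_i>p}1/p_i$, so that $\Theta=1/p+\theta$ when $l<n$. A group of variables may be empty, and then averages over it are omitted. If $l=n$, we set $p=\gamma+1$; this value is only an auxiliary parameter.

\begin{Definition}
A function $u\in L^\infty(\R^n)\cap W^{s,q}_{\loc}(\Omega)$ with $\partial_iu\in L^{p_i}_{\loc}(\Omega)$, $i=1,\dots,n$, is a weak solution of \eqref{main} if
\begin{equation}\label{weak}
\int_\Omega\mathcal A(x,\nabla u)\cdot\nabla\phi\,dx+\mathcal N(u,\phi)=0
\end{equation}
for every $\phi\in C_c^\infty(\Omega)$, where
\[
\mathcal N(u,\phi)=\int_{\R^n}\int_{\R^n}J_q(u(x)-u(\bx))(\phi(x)-\phi(\bx))K(x,\bx)\,dx\,d\bx.
\]
\end{Definition}

\begin{Remark}\label{rk}
By mollification, \eqref{weak} holds for all bounded $\phi\in W^{s,q}(\R^n)$ with compact support in $\Omega$ and $\partial_i\phi\in L^{p_i}$. If $\gamma<p_1$, the fractional regularity is automatic. Indeed, a bounded, compactly supported $f$ with $\nabla f\in L^{p_1}$ satisfies $\|f(\cdot+h)-f\|_q^q\le C_f|h|^{\min\{q,p_1\}}$, and $\min\{q,p_1\}>\gamma$. Note also that $\pm u+\mathrm{const}$ solves an equation with the same data as $u$.
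\end{Remark}

We use the following standard fact, see \cite[Chapter I, Lemma 4.1]{DiB}.

\begin{Lemma}\label{iteration}
Let $c_0,b>1$ and $\beta>0$. If $Y_j\ge0$, $Y_{j+1}\le c_0b^jY_j^{1+\beta}$ for all $j\ge0$, and $Y_0\le c_0^{-1/\beta}b^{-1/\beta^2}$, then $Y_j\to0$.
\end{Lemma}

\begin{Definition}
The tail of $u$ on a box $Q$ is
\[
\Tail(u;Q)=\sup_{x\in Q}\int_{\R^n}\frac{u_-(\bx)^{q-1}}{|x-\bx|^{n+\gamma}}\,d\bx.
\]
For $k,\rho>0$, the intrinsic box $Q(k,\rho)$ is the box with radii $\max\{k\rho^{1/p_i},(k^q\rho)^{1/\gamma}\}$.
\end{Definition}

For $0<\lambda\le1$ we have
\begin{equation}\label{nest}
Q(k,\lambda\rho)\subset\lambda^{1/P}Q(k,\rho),\qquad\lambda^{1/s}Q(k,\rho)\subset Q(\lambda k,\rho)\subset Q(k,\rho).
\end{equation}

\section{Energy estimates}

\begin{Lemma}\label{energy}
Let $u$ be a weak solution of \eqref{main} with $u\ge0$ in a box $Q\Subset\Omega$ with radii $r_i$. Let $k>0$ and $L\ge1$. Let $0\le\eta\le1$ be a Lipschitz function that vanishes outside $Q$ and satisfies $|\partial_i\eta|\le L/r_i$. Put
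\[
\phi=(k-u)_+\eta^P,\qquad G_k(x)=\int_{\R^n}(u(\bx)-k)_+^{q-1}K(x,\bx)\,d\bx.
\]
Then
\begin{equation}\label{energyest}
\begin{split}
&\int e(\nabla\phi)\,dx+\iint|\phi(x)-\phi(\bx)|^qK\,dx\,d\bx+\int\phi\,G_k\,dx\\
&\qquad\le CL^P\Big(\sum_i\Big(\frac k{r_i}\Big)^{p_i}+\frac{k^q}{(\min_ir_i)^\gamma}+k\Tail(u;Q)\Big)|\{\phi>0\}|.
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
We test \eqref{weak} with $\phi$, and write $A=\{\phi>0\}$ and $w=(k-u)_+$.

\textbf{The local term.} We have $w\le k$ in $A$ and $(P-1)p_i'\ge P$. By \eqref{structure} and Young's inequality,
\[
-\int\mathcal A(x,\nabla u)\cdot\nabla\phi\,dx\ge c\int_A\eta^Pe(\nabla u)\,dx-CL^P\sum_i\Big(\frac k{r_i}\Big)^{p_i}|A|.
\]
Since $e(\nabla\phi)\le C\eta^Pe(\nabla u)+CL^P\sum_i(k/r_i)^{p_i}$ in $A$, we may replace the first integral on the right by $\int e(\nabla\phi)\,dx$.

\textbf{The nonlocal term.} By symmetry it suffices to consider pairs with $u(x)\ge u(\bx)$. Put $a=w(x)$, $b=w(\bx)$, $\chi=\eta(x)^{P/q}$ and $\bar\chi=\eta(\bx)^{P/q}$, so that $0\le a\le b$. We claim that
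\begin{equation}\label{pointwise}
\begin{split}
&J_q(u(x)-u(\bx))(\phi(\bx)-\phi(x))\\
&\qquad\ge c|\phi(x)-\phi(\bx)|^q+c\phi(\bx)(u(x)-k)_+^{q-1}-Cab^{q-1}|\chi-\bar\chi|^q.
\end{split}
\end{equation}
If $a=0$, then either $b=0$ or $u(x)-u(\bx)=b+(u(x)-k)_+$, and the claim follows from $\phi(\bx)\le b$. If $a>0$, the left-hand side equals
\[
(b-a)^q\bar\chi^q-a(b-a)^{q-1}(\chi^q-\bar\chi^q).
\]
We use $\chi^q-\bar\chi^q\le C(\bar\chi^{q-1}|\chi-\bar\chi|+|\chi-\bar\chi|^q)$ and Young's inequality to bound this from below by $\frac12(b-a)^q\bar\chi^q-Cab^{q-1}|\chi-\bar\chi|^q$. Since $|\phi(x)-\phi(\bx)|\le(b-a)\bar\chi+qa|\chi-\bar\chi|$, we obtain \eqref{pointwise}.

The last term in \eqref{pointwise} vanishes unless $x\in A$ or $\bx\in A$. If $u(\bx)\ge0$, it is at most $Ck^q|\chi-\bar\chi|^q$ in absolute value. If $u(\bx)<0$ and it does not vanish, then $\bx\notin Q$ and $x\in A$, and we get the additional contribution $Cku_-(\bx)^{q-1}$. Finally, for each $x$,
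\[
\int|\eta(x)^{P/q}-\eta(\bx)^{P/q}|^qK(x,\bx)\,d\bx\le CL^\gamma(\min_ir_i)^{-\gamma}.
\]
Integrating \eqref{pointwise} and adding the local term gives \eqref{energyest}.
\end{proof}

Next we prove a De Giorgi type lemma. It holds for all values of $\Theta$.

\begin{Lemma}\label{DG}
There is $\nu\in(0,1)$, depending only on the data, with the following property. Let $u$ be a weak solution with $u\ge0$ in $Q=Q(k,\rho)\Subset\Omega$ and $k\Tail(u;Q)\le1/\rho$. If $l=0$, assume also that the radii of $Q$ are $k\rho^{1/p_i}$. If $|Q\cap\{u<k\}|\le\nu|Q|$, then $u\ge k/2$ in $\frac12Q$.
\end{Lemma}

\begin{proof}
Let $k_j=\frac12(1+2^{-j})k$, $Q_j=\frac12(1+2^{-j})Q$, $A_j=Q_j\cap\{u<k_j\}$ and $Y_j=|A_j|/|Q|$. Apply Lemma \ref{energy} at the level $k_j$, with $L=2^{j+2}$ and a cutoff function equal to $1$ in $Q_{j+1}$ and to $0$ outside $Q_j$. The right-hand side of \eqref{energyest} is at most $C2^{jP}|A_j|/\rho$. The function $f=\phi/k$ takes values in $[0,1]$, vanishes outside $A_j$, and is at least $2^{-j-2}$ in $A_{j+1}$.

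Let $r_i$ be the radii of $Q$ and let $h$ be a vector in the $i$th coordinate direction with $|h|\le\tau r_i$, where $0<\tau\le1$. We claim that
\begin{equation}\label{transl}
\|f(\cdot+h)-f\|_1\le C2^{jP}\tau^s|A_j|.
\end{equation}
If $r_i=k\rho^{1/p_i}$, the left-hand side is at most $\tau\int_{A_j}(1+\rho|\partial_i\phi|^{p_i})\,dx$, and \eqref{transl} follows. Otherwise $r_i^\gamma=k^q\rho$ and $l\ge1$, so the lower bound in \eqref{kernel} is available. Writing $h=h'+(h-h')$ and averaging over $|h'|<|h|$, we get
\[
\|\phi(\cdot+h)-\phi\|_q^q\le C|h|^\gamma\iint|\phi(x)-\phi(\bx)|^qK\,dx\,d\bx\le Ck^q\tau^\gamma2^{jP}|A_j|,
\]
and H\"older's inequality gives \eqref{transl}.

Suppose that $Y_j>0$ and put $\tau=(2^{j+3}Y_j)^{1/n}$. If $\tau\le1$, the average $\bar f(x)$ of $f$ over $x+\tau Q$ is at most $2^{-j-3}$. By \eqref{transl},
\[
2^{-j-3}|A_{j+1}|\le\|f-\bar f\|_1\le C2^{jP}\tau^s|A_j|.
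\]
If $\tau>1$, then $Y_{j+1}\le Y_j\le2^{j+3}Y_j^2$. In both cases $Y_{j+1}\le C2^{j(P+2)}Y_j^{1+s/n}$, and Lemma \ref{iteration} applies.
\end{proof}

\section{Trace estimates}
In this section $l<n$ and $\Theta\le1$, so in particular $\theta<1$. Only the variables $y$ and $z$ occur, and $e(\nabla f)$ is the sum over the variables on which $f$ is defined. We write $I=(-1,1)$ and
\[
Z_\tau=\prod_{p_i>p}(-\tau^{1/p_i},\tau^{1/p_i})\subset I^d,\qquad0<\tau\le1,
\]
so that $|Z_\tau|=2^d\tau^\theta$. We recall the anisotropic Morrey inequality.

\begin{Lemma}\label{morrey}
A function $g:I^d\to[0,1]$ with $e(\nabla g)\in L^1(I^d)$ has a continuous representative, and
\[
\osc_{Z_\tau}g\le C\Big(\tau^{1-\theta}\int_{Z_\tau}e(\nabla g)\,dz\Big)^{1/P}.
\]
\end{Lemma}

\begin{proof}
Denote the quantity in parentheses by $E$. We may assume that $E\le1$. If $Z\subset Z_\tau$ is a translate of $Z_{2^{-j}\tau}$, Poincar\'e's inequality gives
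\[
\fint_Z\Big|g-\fint_Zg\Big|\le C\sum_i(2^{-j}\tau)^{1/p_i}\Big(\fint_Z|\partial_ig|^{p_i}\Big)^{1/p_i}\le C(2^{-j(1-\theta)}E)^{1/P}.
\]
We sum over a nested sequence of such boxes shrinking to a point. This proves the estimate, and its translates give continuity.
\end{proof}

Consequently, if $f$ is bounded and has finite energy, then $f(y,\cdot)$ is continuous for almost every $y$, and the trace $f(y,0)$ is a well defined measurable function. The next result is a version of De Giorgi's isoperimetric lemma for this trace. The last step of its proof follows the idea of Brezis \cite{Br} for recognizing constant functions.

\begin{Lemma}\label{iso}
For all $E,\delta>0$ there is $\delta'>0$ with the following property. If $f:I^m\times I^d\to[0,1]$ satisfies $\int e(\nabla f)\le E$ and
\[
|\{y:f(y,0)=0\}|\ge\delta,\qquad|\{y:f(y,0)=1\}|\ge\delta,
\]
then $|\{y:0<f(y,0)<1\}|\ge\delta'$.
\end{Lemma}

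\begin{proof}
Suppose that $f_j$ is a sequence of counterexamples with $\delta'=1/j$. A subsequence converges in $L^1$ to a function $f$ with $\int e(\nabla f)\le E$. By Lemma \ref{morrey}, the trace of $f_j$ differs from $\fint_{Z_\tau}f_j(\cdot,z)\,dz$ by at most $C(\tau^{1-\theta}E)^{1/P}$ in $L^1(I^m)$, and the same holds for $f$. Hence the traces converge in $L^1(I^m)$. Therefore $f(\cdot,0)$ is the characteristic function $\chi_S$ of a set with $\delta\le|S|\le2^m-\delta$.

Put $F_\tau(y)=\fint_{Z_\tau}f(y,z)\,dz$ and $E(\tau)=\int_{I^m\times Z_\tau}e(\nabla f)$. By Lemma \ref{morrey} and by Jensen's inequality,
\[
|\{|F_\tau-\chi_S|\ge\tfrac13\}|\le C\tau^{1-\theta}E(\tau),\qquad\int_{I^m}|\nabla F_\tau|^p\,dy\le C\tau^{-\theta}E(\tau).
\]
Let $h\in\R^m$ be small and take $\tau=|h|^p$. If $\chi_S(y+h)\ne\chi_S(y)$, then $|F_\tau-\chi_S|\ge\frac13$ at one of the two points, or $|F_\tau(y+h)-F_\tau(y)|\ge\frac13$. Thus
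\[
\int_{I^m\cap(I^m-h)}|\chi_S(y+h)-\chi_S(y)|\,dy\le C|h|^{p(1-\theta)}E(|h|^p).
\]
The assumption $\Theta\le1$ means that $p(1-\theta)\ge1$. If $d\ge1$, then $E(\tau)\to0$ as $\tau\to0$, and if $d=0$, then $p(1-\theta)=p>1$. In both cases the right-hand side is $o(|h|)$. So $\nabla\chi_S=0$ in the sense of distributions, which is a contradiction.
\end{proof}

\section{Expansion of positivity}

\begin{Lemma}\label{expansion}
Assume that $\Theta\le1$ and let $N\ge1$. There are $\eps\in(0,1)$ and $A\ge2$, depending only on the data and $N$, with the following property. Let $\omega,\rho>0$ be such that the numbers $\tau_i=\omega^{1/s-1}\rho^{1/\gamma-1/p_i}$ satisfy
\begin{equation}\label{scales}
\tau_i\ge A\ \text{ if }p_i<\gamma,\qquad\tau_i\ge\frac1N\ \text{ if }p_i=\gamma,\qquad\tau_i\le\frac1A\ \text{ if }p_i>\gamma.
\end{equation}
Let $u$ be a weak solution with $0\le u\le\omega$ in $Q^*=AQ(\omega,\rho)\Subset\Omega$ and
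\begin{equation}\label{tailhyp}
\Tail(u;Q^*)+\Tail(\omega-u;Q^*)\le\frac1{A\omega\rho}.
\end{equation}
Then $u\ge\eps\omega/2$ in $A^{-1}Q(\omega,\rho)$, or $\omega-u\ge\eps\omega/2$ in $A^{-1}Q(\omega,\rho)$.
\end{Lemma}

\begin{proof}
We choose $\eps$ in the course of the proof, and then $A$ large in terms of $\eps$ and $N$. For $\eps\le\kappa\le1$ put
\[
\rho_\kappa=\kappa^{-p}\rho,\qquad r_i(\kappa)=\kappa\omega\rho_\kappa^{1/p_i}=\kappa^{1-p/p_i}\omega\rho^{1/p_i}.
\]
In the $y$ directions, $r_i(\kappa)=\omega\rho^{1/p}=:r$ does not depend on $\kappa$. In the $z$ directions it increases with $\kappa$. Let
\[
k=\eps\omega,\qquad Q=Q(k,\rho_\eps),\qquad R=N\eps(\omega^q\rho_\eps)^{1/\gamma},\qquad X=(-R,R)^l.
\]
We have $R/r_i(\eps)=N\tau_i\eps^{p/p_i-p/\gamma}$. For large $A$, \eqref{scales} therefore gives
\begin{equation}\label{order}
r_i(\eps)\le R\ \text{ for }i\le l,\qquad R\le r_i(\eps)\ \text{ for }i>l.
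\end{equation}
Also $(k^q\rho_\eps)^{1/\gamma}\le R$. Hence the radii of $Q$ are at most $R$ for $i\le l$ and equal $r_i(\eps)$ for $i>l$.

Let $B_\kappa$ be the box with radii $R$ for $i\le l$ and $2r_i(\kappa)$ for $i>l$. For large $A$, the boxes $2B_\kappa$ and $2Q$ lie in $Q^*$, and $A^{-1}Q(\omega,\rho)\subset\frac12Q$ by \eqref{nest}. Moreover, \eqref{tailhyp} gives $\kappa\omega\Tail(u;Q^*)\le1/\rho_\kappa$ for all $\kappa\in[\eps,1]$, and likewise for $\omega-u$.

After replacing $u$ by $\omega-u$ if necessary, we may assume that
\begin{equation}\label{half}
u(\xi,y,0)\ge\omega/2\quad\text{on at least half of }X\times(-2r,2r)^m.
\end{equation}
We will show that $|Q\cap\{u<k\}|\le\nu|Q|$. Lemma \ref{DG} then finishes the proof. If $l=n$, we skip Steps 1 and 2 and take $J=0$ and $Y=\emptyset$ in Step 3.

\textbf{Step 1: Uniform energy bounds.} Let $\eps\le\kappa\le1$. For $i\le l$ we have $p_i\le\gamma<p$, so \eqref{order} yields
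\[
\Big(\frac{\kappa\omega}R\Big)^{p_i}\le\Big(\frac\kappa\eps\Big)^{p_i}\frac1{\rho_\eps}\le\frac1{\rho_\kappa}.
\]
Similarly $(\kappa\omega)^qR^{-\gamma}\le(\kappa/\eps)^\gamma/\rho_\eps\le1/\rho_\kappa$. All radii of $B_\kappa$ are at least $R$. Hence Lemma \ref{energy} in $2B_\kappa$ gives
\[
\fint_{B_\kappa}e(\nabla(\kappa\omega-u)_+)\,dx\le C/\rho_\kappa.
\]
We introduce variables $(\hat y,\hat z)\in I^m\times I^d$ by $x_i=2r_i(\kappa)\hat x_i$ for $i>l$, and define
\[
g_{\kappa,\xi}(\hat y,\hat z)=\min\Big\{1,\frac{u(\xi,y,z)}{\kappa\omega}\Big\}.
\]
Then
\begin{equation}\label{E0}
\fint_X\int_{I^m\times I^d}e(\nabla g_{\kappa,\xi})\,d\hat y\,d\hat z\,d\xi\le E_0,
\end{equation}
where $E_0$ depends only on the data. Note that the variable $\hat y=y/(2r)$ is the same for all $\kappa$.

\textbf{Step 2: Spreading in $y$ and $z$.} Let $\delta=\nu/16$, and let $\delta'$ be given by Lemma \ref{iso} for $\delta$ and $E=12\cdot2^PE_0$. Fix an integer $J\ge12\cdot2^m/\delta'$, and require $\eps\le2^{-J-4}$. The sets
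\[
\{(\xi,\hat y)\in X\times I^m:\kappa\omega/2<u(\xi,2r\hat y,0)<\kappa\omega\},\qquad\kappa=2^{-1},\dots,2^{-J},
\]
are disjoint. We fix one of these $\kappa$ for which the set occupies at most the fraction $1/J$ of $X\times I^m$.

By \eqref{half}, for at least one third of the points $\xi\in X$ we have $g_{\kappa,\xi}(\cdot,0)=1$ on at least one quarter of $I^m$. We discard those $\xi$ for which the energy of $g_{\kappa,\xi}$ exceeds $12E_0$, and those for which $|\{\frac12<g_{\kappa,\xi}(\cdot,0)<1\}|\ge\delta'$. By Chebyshev's inequality, each of these conditions removes at most $\frac1{12}$ of $X$. There remains a set $\Xi$ occupying at least $\frac16$ of $X$.

Let $\xi\in\Xi$. Lemma \ref{iso}, applied to $(2g_{\kappa,\xi}-1)_+$, shows that $g_{\kappa,\xi}(\hat y,0)>\frac12$ outside a set of measure $\delta$. Outside another set of measure $\delta$, the energy of $g_{\kappa,\xi}(\hat y,\cdot)$ is at most $12E_0/\delta$. For the remaining $\hat y$, Lemma \ref{morrey} gives $g_{\kappa,\xi}(\hat y,\cdot)>\frac14$ in $Z_\tau$, with $\tau$ depending only on the data. We require that $(2^J\eps)^{1-p/p_i}\le\tau^{1/p_i}$ whenever $p_i>p$. Then, for every $\xi\in\Xi$ and all $\hat y$ outside a set of measure $2\delta$,
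\begin{equation}\label{good}
u(\xi,2r\hat y,z)\ge h:=2^{-J-2}\omega\quad\text{for all $z$ with }|z_i|<2r_i(\eps).
\end{equation}
Let $Y\subset I^m$ be the set of $\hat y$ for which \eqref{good} fails for more than half of the points $\xi\in\Xi$. By Fubini's theorem, $|Y|\le4\delta$.

If $l=0$, then $u\ge h\ge k$ at all points of $Q$ with $\hat y\notin Y$. Since $Q$ corresponds to $\hat y\in\frac12I^m$, a set of measure one, we get $|Q\cap\{u<k\}|\le4\delta|Q|\le\nu|Q|$, as required.

\textbf{Step 3: Spreading in $\xi$.} Let $l\ge1$. Then $\gamma\ge p_1>1$ and the lower bound in \eqref{kernel} holds. Let $Y'$ be the set of $\hat y\in\frac12I^m$ such that $Y$ occupies more than half of $\hat y+\frac R{2r}I^m$. Fubini's theorem gives $|Y'|\le2|Y|\le\nu/2$.

Let $x=(\xi,y,z)\in Q$ with $\hat y\notin Y'$. By \eqref{order} and \eqref{good}, or by \eqref{half} if $l=n$, we have $u\ge h$ on at least $\frac1{24}$ of the cube $X\times((y,z)+(-R,R)^{n-l})$. This cube lies within distance $CR$ of $x$. With $\eps\le2^{-J-4}$ we have $h\ge4k$, and so
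\[
G_{2k}(x)\ge ch^{q-1}R^{-\gamma}.
\]
On the other hand, Lemma \ref{energy} in $2Q$ at the level $2k$ gives
\[
k\int_{Q\cap\{u<k\}}G_{2k}\,dx\le C|Q|/\rho_\eps.
\]
Consequently,
\[
\frac{|Q\cap\{u<k\}|}{|Q|}\le\frac\nu2+\frac{CR^\gamma}{kh^{q-1}\rho_\eps}\le\frac\nu2+CN^\gamma2^{J(q-1)}\eps^{\gamma-1}.
\]
Since $\gamma>1$, this is at most $\nu$ when $\eps$ is small enough.
\end{proof}

\section{Oscillation estimates}

\begin{Theorem}\label{cont}\textup{(\textbf{Continuity}).}
Assume \eqref{structure}, \eqref{kernel} and $\Theta\le1$. Let $u$ be a weak solution of \eqref{main} with $|u|\le M$ in $\R^n$, and let $\Omega'\Subset\Omega$. Then $u$ has a continuous representative in $\Omega$. Its modulus of continuity in $\Omega'$ depends only on the data, $M$ and $\operatorname{dist}(\Omega',\partial\Omega)$. If $sq\notin\{p_1,\dots,p_n\}$, then
\[
|u(x)-u(\bx)|\le C_0|x-\bx|^\alpha,\qquad x,\bx\in\Omega',
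\]
where $\alpha>0$ depends only on the data, and $C_0$ on the data, $M$ and $\operatorname{dist}(\Omega',\partial\Omega)$.
\end{Theorem}

\begin{proof}
We estimate the oscillation around a point of $\Omega'$, which we take to be the origin. If $\gamma$ is one of the $p_i$, fix any $\omega_*\in(0,1)$ and put $N=\omega_*^{1-1/s}$. Otherwise put $\omega_*=0$ and $N=1$. Let $\eps$ and $A$ be given by Lemma \ref{expansion}, and set
\[
\omega_j=2M(1-\tfrac\eps2)^j,\qquad\rho_j=\lambda^j\rho_0,\qquad Q_j=Q(\omega_j,\rho_j).
\]
We choose $\lambda\in(0,\frac12)$ small in terms of the data and $N$, and then $\rho_0$ so small that $Q_0\Subset\Omega$ and \eqref{scales} holds for $(\omega_0,\sqrt\lambda\rho_0)$ in the directions with $p_i\ne\gamma$. Since $\omega_j/2\le\omega_{j+1}\le\omega_j$, for small $\lambda$ the condition \eqref{scales} then holds for $(\omega_j,\sqrt\lambda\rho_j)$ as long as $\omega_j\ge\omega_*$.

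We claim that $\osc_{Q_j}u\le\omega_j$ up to and including the first index with $\omega_j<\omega_*$, and for all $j$ if $\omega_*=0$. This is clear for $j=0$. Assume it for all indices up to $j$, and let $\omega_j\ge\omega_*$. Put $\rho=\sqrt\lambda\rho_j$ and $v=u-\inf_{Q_j}u$. By \eqref{nest}, for small $\lambda$,
\[
Q^*:=AQ(\omega_j,\rho)\subset\tfrac12Q_j,\qquad Q_{j+1}\subset A^{-1}Q(\omega_j,\rho).
\]
The functions $v_-$ and $(\omega_j-v)_-$ vanish in $Q_j$. They are at most $\omega_i$ in $Q_i$ for $i<j$, and at most $\omega_0$ everywhere. For $i\le j$, the distance from $Q^*$ to the complement of $Q_i$ is at least $\frac12(\omega_i^q\rho_i)^{1/\gamma}$. Therefore
\[
\Tail(v;Q^*)+\Tail(\omega_j-v;Q^*)\le C\sum_{i=0}^j\frac{(2\omega_i)^{q-1}}{\omega_i^q\rho_i}\le\frac C{\omega_j\rho_j}=\frac{C\sqrt\lambda}{\omega_j\rho}.
\]
So \eqref{tailhyp} holds for small $\lambda$, and Lemma \ref{expansion} gives $\osc_{Q_{j+1}}u\le\omega_{j+1}$. This proves the claim.

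The box $Q_j$ contains the ball of radius $(\omega_j^q\rho_j)^{1/\gamma}$, and these radii form a geometric sequence. If $\omega_*=0$, we obtain the H\"older estimate. Otherwise the oscillation is less than $\omega_*$ in a ball whose radius depends only on $\omega_*$ and the stated quantities. Since $\omega_*$ is arbitrary, the proof is complete.
\end{proof}

\begin{Corollary}\label{loccor}\textup{(\textbf{The local equation}).}
Assume \eqref{structure} and \eqref{loccrit}. Then every locally bounded weak solution of $\dv\mathcal A(x,\nabla u)=0$ is locally H\"older continuous, and every bounded weak solution in $\R^n$ is constant.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{cont} in subdomains with $K=0$, $q=p_1$ and $s=\frac12$. If $u$ is a bounded solution in $\R^n$, the functions $u(\lambda^{1/p_1}x_1,\dots,\lambda^{1/p_n}x_n)$ solve equations with the same data. They are therefore equicontinuous at the origin, and letting $\lambda\to\infty$ shows that $u$ is constant.
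\end{proof}

\section{Discontinuous solutions of the local equation}
From now on $\Theta>1$, which forces $l<n$ and $d\ge1$. Let $t=x_{l+1}$ be the first of the $y$ variables. Let $\mathcal I$ be the set of indices of $t$ and $z$, and put
\[
D(x)=\sum_{i\in\mathcal I}|x_i|^{p_i}.
\]
In the space $\R^{1+d}$ of the variables $(t,z)$, the set $\{D<\rho\}$ has measure $c\rho^\Theta$. Hence $1/D$ is locally integrable. For the local equation alone one chooses $sq<p_1$, and then $\Theta>1$ is the negation of \eqref{loccrit}.

\begin{Theorem}\label{example}\textup{(\textbf{Failure of De Giorgi's theorem}).}
Assume that $\Theta>1$. There are measurable functions $a_i$ on $\R^n$, lying between two positive constants, and a weak solution $u_0$ of \eqref{local} in $\R^n$ such that
\[
|u_0|\le2,\qquad e(\nabla u_0)\le C/D.
\]
Every neighbourhood of the origin meets both $\{u_0\ge\frac12\}$ and $\{u_0\le-\frac12\}$ in a set of positive measure.
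\end{Theorem}

The solution will depend only on $(t,z)$, and we take $a_i=1$ for $i\notin\mathcal I$. So we work in $\R^{1+d}$. In the rest of this section $i$ ranges over $\mathcal I$, and $j$ over the indices of $z$, for which $p_j>p$.

\begin{Lemma}\label{explicit}
There are $U\in C^1(\{z\ne0\})$, a continuous vector field $\sigma$ on $\{z\ne0\}$ and a continuous function $\varrho\ge D/2$ on $\{z\ne0\}$ with the following properties.
\begin{itemize}
\item[\rm(i)] $|U|<1$, and $U(t,z)\to\operatorname{sign}t$ as $z\to0$, locally uniformly in $t\ne0$.
\item[\rm(ii)] $|\partial_iU|\le C\varrho^{-1/p_i}$, $|\sigma_i|\le C\varrho^{-1/p_i'}$ and $\sigma\cdot\nabla U\ge c/\varrho$.
\item[\rm(iii)] $U\in W^{1,1}_{\loc}(\R^{1+d})$, and $\dv\sigma=0$ in the sense of distributions in $\R^{1+d}$.
\end{itemize}
\end{Lemma}

\begin{proof}
\textbf{The function.} For $v\in(-1,1)$ and $z\ne0$ put $k=1-v^2$ and
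\[
\varrho=\sum_j\Big(\frac{|z_j|}k\Big)^{p_j},\qquad T(v,z)=vk\varrho^{1/p}=v\Big(\sum_j|z_j|^{p_j}k^{p-p_j}\Big)^{1/p}.
\]
Differentiation gives
\[
\partial_vT=\varrho^{1/p}\Big(k+2v^2\sum_j\frac{p_j-p}p\,\frac{(|z_j|/k)^{p_j}}\varrho\Big).
\]
Since $p_j>p$ and $k+v^2=1$, we have
\begin{equation}\label{Tder}
c\varrho^{1/p}\le\partial_vT\le C\varrho^{1/p},\qquad|\partial_jT|\le C\varrho^{1/p-1/p_j}.
\end{equation}
Moreover, $T\to\pm\infty$ as $v\to\pm1$. Thus the equation $T(U(t,z),z)=t$ defines $U\in C^1(\{z\ne0\})$, and we regard $\varrho$ as a function of $(t,z)$ through $v=U$. The bounds for $\partial_iU$ follow from \eqref{Tder}. Since $|t|^p\le\varrho$ and $k\le1$, we have $D\le2\varrho$.

If $z\to0$ while $t$ stays away from $0$, then $|t|^p\le\sum_j|z_j|^{p_j}k^{p-p_j}$ forces $k\to0$. This proves (i). In particular $U$ extends continuously to $\R^{1+d}\setminus\{0\}$. Its gradient is locally integrable, so $U$ is locally absolutely continuous on almost every line parallel to a coordinate axis. Hence $U\in W^{1,1}_{\loc}(\R^{1+d})$.

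\textbf{The flux.} Let $\lambda=d/(\Theta-1)$. Then $\lambda>p$, because $0<\Theta-1<\theta<d/p$. For $b\in\R^d\setminus\{0\}$ put $S(b)=\sum_j|b_j|^{p_j}$, and consider the curve $v\mapsto\Gamma(v,b)=(t,z)$ given by
\[
z_j=b_jk^{1-\lambda/p_j},\qquad t=T(v,z)=vk^{1-\lambda/p}S(b)^{1/p}.
\]
Along this curve $U=v$ and $\varrho=k^{-\lambda}S(b)$, and $|t|\to\infty$ at both ends. The formulas also show that $|\partial_v\Gamma_i|\le C\varrho^{1/p_i}$. The map $\Gamma$ is a $C^1$ diffeomorphism of $(-1,1)\times(\R^d\setminus\{0\})$ onto $\{z\ne0\}$, with Jacobian $k^{d-\lambda\theta}\partial_vT$. We define
\[
\sigma\circ\Gamma=\frac{\varrho^{1/p-1}}{\partial_vT}\,\partial_v\Gamma.
\]
By \eqref{Tder}, the scalar factor is comparable to $1/\varrho$. Since $\nabla U\cdot\partial_v\Gamma=1$, we obtain (ii), and in particular $\sigma\in L^1_{\loc}(\R^{1+d})$. By the choice of $\lambda$,
\[
\varrho^{1/p-1}k^{d-\lambda\theta}=S(b)^{1/p-1}k^{d-\lambda(\Theta-1)}=S(b)^{1/p-1}.
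\]
Therefore, for every $\phi\in C_c^\infty(\R^{1+d})$,
\[
\int\sigma\cdot\nabla\phi\,dx=\int_{\R^d}S(b)^{1/p-1}\int_{-1}^1\frac d{dv}\phi(\Gamma(v,b))\,dv\,db=0.\qedhere
\]
\end{proof}

To obtain \eqref{local}, each product $\sigma_i\partial_iU$ has to be positive, and not only their sum. We achieve this by adding oscillations. Let
\[
\mathcal K=\{(\zeta,\sigma)\in\R^{1+d}\times\R^{1+d}:\zeta_i\sigma_i>0\text{ for every }i\}.
\]

\begin{Lemma}\label{laminate}
If $\zeta\cdot\sigma>0$, there are vectors $\alpha\ne0$ and $\beta$ such that $\alpha\cdot\beta=0$ and $(\zeta,\sigma)\pm(\alpha,\beta)\in\mathcal K$.
\end{Lemma}

\begin{proof}
Put $m_i=\zeta_i\sigma_i$. Since $\sum_im_i>0$, the inequalities $m_i+c_i>0$ define a nonempty open subset of the hyperplane $\sum_ic_i=0$. Choose a point in it with $c_i\notin\{0,m_i\}$ for all $i$. The infimum of $|\alpha_i\sigma_i+\beta_i\zeta_i|$ under the constraint $\alpha_i\beta_i=c_i$ is $0$ if $m_ic_i\le0$, and it is $2\sqrt{m_ic_i}$ if $m_i,c_i>0$. In both cases it is less than $m_i+c_i$. So we can choose $\alpha_i,\beta_i$ with $\alpha_i\beta_i=c_i$ and
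\[
(\zeta_i\pm\alpha_i)(\sigma_i\pm\beta_i)=m_i+c_i\pm(\alpha_i\sigma_i+\beta_i\zeta_i)>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
For $x\in\{z\ne0\}$ define the linear map
\[
S_x(\zeta,\sigma)=\big((\varrho(x)^{1/p_i}\zeta_i)_i,(\varrho(x)^{1/p_i'}\sigma_i)_i\big).
\]
It multiplies $\zeta\cdot\sigma$ by $\varrho(x)$. By Lemma \ref{explicit}, the values $S_x(\nabla U,\sigma)$ lie in a compact subset of $\{\zeta\cdot\sigma>0\}$. By Lemma \ref{laminate}, this set is covered by finitely many open balls $B(W_a,\delta_a)$ with the following property. There are pairs $V_a=(\alpha_a,\beta_a)$ with $\alpha_a\ne0$ and $\alpha_a\cdot\beta_a=0$ such that the closed balls $\overline B(W_a\pm V_a,\delta_a)$ lie in $\mathcal K$. Let $\mathcal K_0$ be the union of these closed balls, and let
\[
\mathcal U=\bigcup_a\bigcup_{|\mu|\le1}B(W_a+\mu V_a,\delta_a).
\]
Then $\mathcal K_0$ is a compact subset of $\mathcal K$, and $\mathcal U$ is open and bounded.

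\textbf{Step 1: One perturbation.} Suppose that $S_x(\nabla u,\tilde\sigma)$ is continuous near a point $x_0\in\{z\ne0\}$, with values in $\mathcal U$. We claim that for every sufficiently small ball $B$ centred at $x_0$ there are $\psi\in C_c^\infty(B)$, with $\sup|\psi|$ as small as we wish, and a divergence free field $\Psi\in C_c^\infty(B)$ such that
\[
S_x(\nabla u+\nabla\psi,\tilde\sigma+\Psi)
\]
lies in $\mathcal U$ throughout $B$, and in $\mathcal K_0$ on a compact subset of measure at least $|B|/2$.

Write the value at $x_0$ as $W_a+\mu V_a+E$ with $|\mu|<1$ and $|E|<\delta_a$. Put $(\alpha,\beta)=S_{x_0}^{-1}V_a$, so that $\alpha\ne0$ and $\alpha\cdot\beta=0$. Let $H$ be a smooth periodic function with $|\mu+H'|\le1$, with equality on nine tenths of each period. Let $\chi\in C_c^\infty(B)$ satisfy $0\le\chi\le1$, with $\chi=1$ on a concentric ball of measure $\frac9{10}|B|$. Define
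\[
\psi=\frac1N\chi(x)H(N\alpha\cdot x),\qquad\Psi=\frac{(\alpha\cdot\nabla\psi)\beta-(\beta\cdot\nabla\psi)\alpha}{|\alpha|^2}.
\]
Then $\dv\Psi=0$ and $(\nabla\psi,\Psi)=\chi H'(N\alpha\cdot x)(\alpha,\beta)+O(1/N)$. If $B$ is small and then $N$ is large, the new value at each point of $B$ is within distance less than $\delta_a$ of $W_a+(\mu+\chi H')V_a$. Here $|\mu+\chi H'|\le1$, with equality on a compact set of measure at least $|B|/2$. This proves the claim.

\textbf{Step 2: Iteration.} Let $O_0$ be an open unit cube of the integer lattice. It does not meet $\{z=0\}$. We start from $(U,\sigma)$. At stage $\iota=0,1,2,\dots$, Vitali's covering theorem gives finitely many disjoint balls as in Step 1 that lie in the open set $O_\iota$ and cover at least half of it. We add the corresponding perturbations, with $|\psi|\le2^{-\iota-3}$. We obtain $O_{\iota+1}$ by removing from $O_\iota$ the compact sets on which the value is now known to lie in $\mathcal K_0$. Then $|O_{\iota+1}|\le\frac34|O_\iota|$, and later stages change nothing outside $O_{\iota+1}$.

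The resulting gradients and fields are thus eventually constant at almost every point. Since $\mathcal U$ is bounded, their components are dominated by $C\varrho^{-1/p_i}$ and $C\varrho^{-1/p_i'}$, so they converge in $L^1(O_0)$. We do this in every lattice cube. In the limit we obtain $u_0\in W^{1,1}_{\loc}(\R^{1+d})$ and a locally integrable field $\sigma_0$ such that
\[
|u_0-U|\le\tfrac14,\qquad\dv\sigma_0=0,\qquad S_x(\nabla u_0,\sigma_0)\in\mathcal K_0\ \text{ almost everywhere}.
\]

\textbf{Step 3: The coefficients.} Put
\[
a_i=\frac{\sigma_{0,i}}{J_{p_i}(\partial_iu_0)}=\frac{\varrho^{1/p_i'}\sigma_{0,i}}{J_{p_i}(\varrho^{1/p_i}\partial_iu_0)}.
\]
Since $\mathcal K_0$ is a compact subset of $\mathcal K$, these functions lie between two positive constants. Also $e(\nabla u_0)\le C/\varrho\le C/D$, which is locally integrable. The identity $\dv\sigma_0=0$ is equation \eqref{local}. The last assertion of the theorem follows from Lemma \ref{explicit}(i) and $|u_0-U|\le\frac14$.
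\end{proof}

\section{Discontinuous solutions of the mixed equation}
The solution $u_0$ varies only in directions with $p_i>sq$. We now show that for this reason the nonlocal term cannot remove its discontinuity.

\begin{Theorem}\label{discont}\textup{(\textbf{Sharpness of the criterion}).}
Assume that $\Theta>1$, and let $a_i$ be the coefficients of Theorem \ref{example}. For every kernel satisfying \eqref{kernel} there are a ball $\Omega$ centred at the origin and a bounded weak solution of \eqref{model} in $\Omega$ that has no representative continuous at the origin.
\end{Theorem}

\begin{proof}
Let $\Omega$ be a ball centred at the origin in which $D\le1$. The constants below do not depend on its radius. For a function $f$ we write $\delta f=f(x)-f(\bx)$.

\textbf{Step 1: Construction.} Let $x\in\Omega$ with $D(x)>0$. In the ball of radius $cD(x)^{1/p}$ around $x$ we have $D\ge cD(x)$, and so $|\nabla u_0|\le CD(x)^{-1/p}$ there. Since $u_0$ is bounded, it follows that
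\begin{equation}\label{nl}
\int_{\R^n}\frac{|\delta u_0|^q}{|x-\bx|^{n+\gamma}}\,d\bx\le CD(x)^{-\gamma/p}.
\end{equation}
The right-hand side is integrable in $\Omega$, because $\gamma<p$.

Let $V$ be the space of $w\in W^{s,q}(\R^n)$ with $w=0$ outside $\Omega$ and $\partial_iw\in L^{p_i}(\R^n)$ for all $i$. We minimize
\[
\sum_i\frac1{p_i}\int_\Omega a_i|\partial_iu|^{p_i}\,dx+\frac1q\iint_{\R^{2n}\setminus(\Omega^c\times\Omega^c)}|\delta u|^qK\,dx\,d\bx
\]
over $u\in u_0+V$. By truncation, a minimizing sequence can be taken with $|u|\le2$. Then $u-u_0$ is bounded in $V$, by \eqref{kernel} if $\gamma\ge p_1$ and by Remark \ref{rk} if $\gamma<p_1$. So a minimizer $u$ with $|u|\le2$ exists. It is a weak solution of \eqref{model}, and \eqref{weak} holds for all $\phi\in V$. We show that $w=u-u_0$ satisfies $|w|\le\frac14$ when $\Omega$ is small. By Theorem \ref{example}, this completes the proof.

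\textbf{Step 2: Energy estimate for $w$.} Let $k\ge0$ and $\phi=(w-k)_+$. The product $J_q(\delta u)\delta\phi$ can be negative only if $\delta u$ and $\delta w$ have opposite signs, and then $|\delta u|+|\delta w|=|\delta u_0|$. Hence $J_q(\delta u)\delta\phi\ge-|\delta u_0|^q$. We test the equations of $u$ and $u_0$ with $\phi$, subtract, and use \eqref{nl}. This gives
\[
\sum_i\int_{\{w>k\}}\big(J_{p_i}(\partial_iu)-J_{p_i}(\partial_iu_0)\big)\partial_iw\,dx\le C\int_{\{w>k\}}D^{-\gamma/p}\,dx.
\]
For $a>1$, $0<\epsilon\le1$ and $\alpha,\beta\in\R$ we have
\[
\epsilon|\beta|^a\le C(a)\big(J_a(\alpha+\beta)-J_a(\alpha)\big)\beta+\epsilon^2|\alpha|^a.
\]
This is obvious if $|\beta|<\epsilon|\alpha|$. Otherwise it follows from $(J_a(\alpha+\beta)-J_a(\alpha))\beta\ge c(a)(|\alpha|+|\beta|)^{a-2}\beta^2$. Fix $\mu>0$ so small that $\gamma/p\le1-2\mu$ and $\mu/(p_1-1)\le1-2\mu$. Taking $\epsilon=D^\mu$ and using $e(\nabla u_0)\le C/D$, we obtain
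\begin{equation}\label{wenergy}
\int_{\{w>k\}}D^\mu e(\nabla w)\,dx\le C\int_{\{w>k\}}D^{2\mu-1}\,dx.
\end{equation}

\textbf{Step 3: A Hardy inequality.} Let $f\in V$ with $0\le f\le1$. The vector field with components $D^{\mu-1}x_i/p_i$ for $i\in\mathcal I$, and $0$ otherwise, has distributional divergence $(\Theta+\mu-1)D^{\mu-1}$. Its $i$th component is at most $D^{\mu-1/p_i'}$ in absolute value, so it belongs to $L^{p_i'}(\Omega)$. Testing with $f^P$ gives
\[
(\Theta+\mu-1)\int f^PD^{\mu-1}\,dx\le P\sum_{i\in\mathcal I}\int f^{P-1}|\partial_if|D^{\mu-1/p_i'}\,dx.
\]
By Young's inequality and $(P-1)p_i'\ge P$,
\begin{equation}\label{hardy}
\int f^PD^{\mu-1}\,dx\le C\int D^\mu e(\nabla f)\,dx.
\end{equation}

\textbf{Step 4: Iteration.} For $j=0,1,2,\dots$ let $k_j=\frac14(1-2^{-j})$, $A_j=\{w>k_j\}$ and
\[
Y_j=\int_{A_j}D^{2\mu-1}\,dx,\qquad f_j=\min\{1,2^{j+3}(w-k_j)_+\}.
\]
Then $f_j=1$ in $A_{j+1}$. By \eqref{wenergy} and \eqref{hardy},
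\[
\int_{A_{j+1}}D^{\mu-1}\,dx\le C2^{jP}Y_j.
\]
Furthermore, $|\partial_if_j|\le D^\mu|\partial_if_j|^{p_i}+D^{-\mu/(p_i-1)}$ in $A_j$, and the last term is at most $D^{2\mu-1}$. So the Sobolev inequality for $W^{1,1}$ gives
\[
|A_{j+1}|^{1-1/n}\le C\int|\nabla f_j|\,dx\le C2^{jP}Y_j.
\]
With $\vartheta=\mu/(1-\mu)$, H\"older's inequality yields
\[
Y_{j+1}\le\Big(\int_{A_{j+1}}D^{\mu-1}\,dx\Big)^{1-\vartheta}|A_{j+1}|^\vartheta\le C2^{2jP}Y_j^{1+\vartheta/(n-1)}.
\]
Finally, $Y_0\le\int_\Omega D^{-1}\,dx$, which tends to $0$ with the radius of $\Omega$. For a small ball, Lemma \ref{iteration} gives $w\le\frac14$. The same argument applies to $-w$.
\end{proof}

\end{document}
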